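\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}

\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Rm}{Rm}
\def\dbar{\bar\partial}
\def\dJ{\partial_J}
\def\cB{\mathcal{B}}
\def\cH{\mathcal{H}}
\def\cS{\mathcal{S}}
\def\cZ{\mathcal{Z}}
\def\bC{\mathbb{C}}
\def\bH{\mathbb{H}}
\def\bR{\mathbb{R}}

\begin{document}

\title[The intersection form is semidefinite]{The intersection form on complete non-compact hyperk\"ahler manifolds is semidefinite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Hodge index theorem for all complete, non-compact, irreducible hyperk\"ahler manifolds: the map from compactly supported to ordinary cohomology vanishes outside the middle degree, and the intersection form is semidefinite. Nothing is assumed about the metric or the topology at infinity. The main step is to show that $L^2$ harmonic forms outside the middle degree are exact.
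\end{abstract}

\maketitle

This article is about the intersection form of an arbitrary complete hyperk\"ahler manifold. Let $(M,g,I,J,K)$ be a connected, complete hyperk\"ahler manifold of real dimension $4n$, with K\"ahler forms $\omega_I,\omega_J,\omega_K$ and its complex orientation. We call $M$ \emph{irreducible} if $0$ and $TM$ are the only parallel subbundles of $TM$ that are invariant under $I,J,K$. This holds if the holonomy group is $\Sp(n)$.

Cohomology will have real coefficients and may be infinite dimensional. The intersection form is the pairing $\gamma\cdot\gamma'=\int_M\gamma\wedge\gamma'$ on $H_c^*(M)$. By Poincar\'e duality its radical is the kernel of $H_c^*(M)\to H^*(M)$. We will prove:

\begin{theorem}\label{main}
Let $M$ be a complete hyperk\"ahler manifold of real dimension $4n$. Suppose that $M$ is non-compact and irreducible, or that it is simply connected and has no compact de Rham factor. Then:
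\begin{enumerate}
\item The map $H^d_c(M)\to H^d(M)$ is zero for all $d\neq 2n$.
\item We have $(-1)^n\,\gamma\cdot\gamma\geq 0$ for all $\gamma\in H_c^{2n}(M)$.
\end{enumerate}
\end{theorem}

Both statements fail for the product of a K3 surface with $T^*\mathbb{P}^1$, so compact factors have to be excluded.

The S-duality conjectures of Sen and Vafa--Witten led to the computation of many such intersection forms (see \cite{HauselS}). The form is definite for monopole moduli spaces \cite{SS}, for quiver varieties without loops \cite{Nakajima} and for toric hyperk\"ahler varieties \cite{HS}. For moduli spaces of $\mathrm{PGL}_r$-Higgs bundles of coprime degree it is zero, by Hausel \cite{Hausel} for $r=2$ and by Heinloth \cite{Heinloth} in general.

Two general results explain the sign in these examples. The first is algebraic. For the half-dimensional components of a fiber of a projective morphism, such as the Hitchin map, semidefiniteness follows from the Hodge--Riemann relations of de Cataldo and Migliorini \cite{dCM}. For fibered surfaces this is Zariski's lemma. The second is a theorem of Hitchin \cite[Theorem 4]{Hitchin}, based on \cite{Gromov,JZ}: if one of the K\"ahler forms has a primitive of linear growth, then every $L^2$ harmonic form is primitive of type $(n,n)$. Its consequences for the intersection form are discussed in \cite{HHM,HS}.

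Both results need a structure at infinity that a complete hyperk\"ahler manifold need not have. The three K\"ahler classes can be linearly independent, so that no K\"ahler form is exact, and the topology can be of infinite type \cite{AKL,Goto}. For $n=1$ the Bochner formula for self-dual forms makes such hypotheses unnecessary. Theorem \ref{main} says that they are unnecessary in every dimension. In geometric terms it reads:

\begin{corollary}\label{cycles}
Let $M$ be as in Theorem \ref{main}. Say that a real homology class \emph{comes from infinity} if it can be represented in the complement of any compact set.
\begin{enumerate}
\item All classes of degree $\neq 2n$ come from infinity. A class $Z$ of degree $2n$ satisfies $(-1)^nZ\cdot Z\geq0$, with equality if and only if it comes from infinity.
\item If $N,N'\subset M$ are closed oriented submanifolds, each Lagrangian for one of the K\"ahler forms, then
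$$\chi(N)\geq 0\quad\text{and}\quad (N\cdot N')^2\leq\chi(N)\chi(N').$$
\end{enumerate}
\end{corollary}

Part (2) applies to compact holomorphic Lagrangian submanifolds. For instance, a cubic threefold never occurs as one. Here completeness is essential, since every real analytic K\"ahler manifold is a holomorphic Lagrangian in a possibly incomplete hyperk\"ahler manifold \cite{Feix,Kaledin}.

Our starting point was Heinloth's proof, in which intersection numbers vanish because cycles can be moved off the nilpotent cone. On a general $M$ there is no fibration along which cycles could move, so we move differential forms. This gives the following statement, which implies Theorem \ref{main}.

\begin{theorem}\label{exact}
Let $M$ be as in Theorem \ref{main}. Then every $L^2$ harmonic form on $M$ of degree $\neq 2n$ is exact.
\end{theorem}

We do not prove that these forms vanish, as they do under Hitchin's hypothesis. Exactness is all that is needed for the topological statements.

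The idea is the following. Let $\Omega$ be the holomorphic symplectic form. Verbitsky \cite{Verbitsky} showed that the K\"ahler identities have an analogue for the $\partial$-complex, in which any positive $\partial$-closed $(2,0)$-form can play the role of the K\"ahler form. We use the forms $\Omega+\lambda\,\partial\dJ\psi$, where $\psi$ has bounded gradient and is strictly plurisubharmonic in the quaternionic sense of \cite{AV}. (In K\"ahler geometry such changes of metric are a classical tool, see e.g.\ \cite{OT}.) The norm of the harmonic representative of a primitive class turns out to be independent of $\lambda$. On the other hand, the pointwise norm on $(p,q)$-forms with $p<n$ tends to infinity with $\lambda$. So the harmonic representatives tend to $0$ on every compact set.

There are two obstacles. The more serious one is that the deformed metrics are not K\"ahler, and their harmonic forms are $\partial$-closed but in general not $d$-closed. They have to be corrected by forms of other types. This requires an estimate for $\dbar$, although we have no bound on the curvature. We obtain it by writing $\dbar$ as the commutator of $\dJ$ with an operator of order zero. Each correction then costs a factor $\lambda$ in the squared norm, and this is exactly what is gained on compact sets by lowering $p$ by one.

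The other obstacle is the existence of $\psi$. Here we adapt the arguments of Wu \cite{Wu} and Ni--Tam \cite{NT} for K\"ahler manifolds of non-negative bisectional curvature. They apply because the quaternionic analogue of the bisectional curvature is zero.

Section 1 proves the three results above, taking the existence of $\psi$ as an assumption. Section 2 constructs $\psi$. It uses only the definitions of Section \ref{notation}.

\section{The intersection form}

\subsection{Differentials and the quaternionic Hessian}\label{notation}
Types of forms refer to $I$, and $E:=\Lambda^{1,0}$. We normalize the multiple $\Omega$ of $\omega_J+\sqrt{-1}\,\omega_K$ so that every fiber of $E$ has a unitary basis $e^1,\dots,e^{2n}$ with
$$\Omega=\sum_{i=1}^n e^{2i-1}\wedge e^{2i}.$$
Such bases will be called \emph{adapted}. Any two differ by an element of $\Sp(n)$. We write $Z_1,\dots,Z_{2n}$ for the dual basis of $T^{1,0}M$. The quaternionic structure of $E$ is the parallel antilinear map given by
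$$\tau e^{2i-1}=e^{2i},\qquad \tau e^{2i}=-e^{2i-1}.$$
We extend it multiplicatively to $\Lambda^{*,0}$. Using the Levi-Civita connection we have three odd derivations of the algebra of all complex forms:
$$\partial=\sum_a e^a\wedge\nabla_{Z_a},\qquad \dbar=\sum_a\bar e^a\wedge\nabla_{\bar Z_a},\qquad \dJ:=\sum_a\tau e^a\wedge\nabla_{\bar Z_a}.$$
Note that $\dJ$ has bidegree $(1,0)$. Let $R$ be the even derivation of order zero defined by $R(\tau e^a)=\bar e^a$ and $R(\bar e^a)=0$. It is complex linear, parallel and of bidegree $(-1,1)$.

For a symmetric bilinear form $h$ on $TM$ put
$$h^+(X,Y):=\frac14\sum_{A\in\{1,I,J,K\}}h(AX,AY).$$
This is the orthogonal projection onto the parallel subbundle $\cS$ of symmetric forms invariant under $I,J,K$. An element of $\cS$ is diagonal for some decomposition of the tangent space into $n$ orthogonal quaternionic lines. The \emph{quaternionic Hessian} of a real function $\psi$ is $\Hess^+\psi:=(\nabla^2\psi)^+$.

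\begin{lemma}\label{relations}
We have
$$\dJ^2=0,\qquad \partial\dJ+\dJ\partial=0,\qquad \dbar=R\dJ-\dJ R.$$
If $\Hess^+\psi$ has the eigenvalues $\mu_1,\dots,\mu_n$ on orthogonal quaternionic lines, then in a corresponding adapted basis
$\partial\dJ\psi=2\sum_i\mu_i\,e^{2i-1}\wedge e^{2i}$.
\end{lemma}

\begin{proof}
The formula for $\dbar$ holds because $R$ is a parallel derivation. Consider the $\Sp(n)$-equivariant map
$$\pi\colon T^*_\bC\otimes T^*_\bC\to\Lambda^2E,\qquad \pi(\eta)=\sum_{a,b}\eta(Z_a,\bar Z_b)\,e^a\wedge\tau e^b.$$
It kills every copy of the irreducible representation $S^2E$, which does not occur in $\Lambda^2E$. As a $2$-form, the curvature of $\nabla$ lies in $\mathfrak{sp}(n)_\bC\cong S^2E\subset\Lambda^{1,1}$. Now $\dJ^2$ is given by its $(0,2)$-part and $\partial\dJ+\dJ\partial$ by its image under $\pi$, so both vanish.

The complement of $\cS_\bC$ in $S^2T_\bC^*$ consists of three copies of $S^2E$. Hence $\partial\dJ\psi=\pi(\nabla^2\psi)=\pi(\Hess^+\psi)$, which gives the last formula.
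\end{proof}

For the rest of this section $M$ is any complete hyperk\"ahler manifold satisfying the following condition. By Proposition \ref{existence}, the manifolds of Theorem \ref{main} satisfy it.

\begin{assumption}\label{assum}
There are a smooth function $\psi\colon M\to\bR$ and a constant $C$ such that $|d\psi|\leq C$ and $0<\Hess^+\psi\leq Cg$ at every point.
\end{assumption}

The eigenvalues of $\Hess^+\psi$ are allowed to tend to $0$ at infinity at any rate.

\subsection{A family of Hodge theories}
For $\lambda\geq0$ define
$$Q_\lambda:=\Omega+\lambda\,\partial\dJ\psi=\sum_i q_i\,e^{2i-1}\wedge e^{2i},\qquad q_i=1+2\lambda\mu_i.$$
By Lemma \ref{relations} we have $\partial Q_\lambda=\dJ Q_\lambda=0$. The form $Q_\lambda$ and $\tau$ determine a smooth Hermitian metric on $E$, for which the vectors $\sqrt{q_i}\,e^{2i-1},\sqrt{q_i}\,e^{2i}$ are orthonormal. We give $\Lambda^{p,0}$ the induced metric, multiplied by the function $Q_\lambda^n/\Omega^n=q_1\cdots q_n$. On $\Lambda^{0,q}$ we keep the metric defined by $g$. This gives a metric $\langle\,,\rangle_\lambda$ on $\Lambda^{p,q}=\Lambda^{p,0}\otimes\Lambda^{0,q}$.

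Explicitly, the monomials in the $e^a,\bar e^a$ are orthogonal. If a monomial $m$ contains $N_i\in\{0,1,2\}$ of the factors $e^{2i-1},e^{2i}$, then
\begin{equation}\label{weights}
|m|_\lambda^2=\prod_{i=1}^n q_i^{\,1-N_i}.
\end{equation}
We integrate against the volume form of $g$ to obtain $(\,,)_\lambda$ and $\|\cdot\|_\lambda$. For fixed $\lambda$ the $q_i$ are bounded above and below, so all these norms define the same space $L^2$. For $\lambda=0$ we recover the usual norms, and we then drop the index.

\begin{lemma}\label{estimates}
There is a constant $C_1$, and for every compact set $U\subset M$ a constant $c_U>0$, such that for all $\lambda\geq1$ and all $(p,q)$-forms $u$:
\begin{enumerate}
\item $|Ru|_\lambda^2\leq C_1\lambda\,|u|_\lambda^2$ on $M$,
\item $|u|^2_\lambda\geq c_U\lambda^{n-p}|u|^2$ on $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $q_i\leq(1+2C)\lambda$ on $M$. The operator $R$ is a sum of $2n$ terms, each of which removes one factor $e^a$ and adds one factor of type $(0,1)$. By \eqref{weights} each term has squared operator norm at most $\max_i q_i$. This proves (1). On $U$ the ratios $q_i/\lambda$ are also bounded below by a positive constant, and $\sum_i(1-N_i)=n-p$. This proves (2).
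\end{proof}

Fix $\lambda$. Let $L:=Q_\lambda\wedge{}$, and let $\Lambda,\partial^*,\dJ^*$ be the formal adjoints of $L,\partial,\dJ$ for $(\,,)_\lambda$. To compute them we use a pairing that does not depend on $\lambda$. For $\varphi\in\Lambda^{p,0}$, $\varphi'\in\Lambda^{2n-p,0}$ and $\xi,\xi'\in\Lambda^{0,q}$ put
$$\beta(\varphi\wedge\xi,\varphi'\wedge\xi'):=\frac{\varphi\wedge\tau\varphi'}{\Omega^n/n!}\,\langle\xi,\xi'\rangle,\qquad B(u,v):=\int_M\beta(u,v).$$
The form $\beta$ is sesquilinear and parallel, and $B$ is continuous on $L^2$. Let $u$ have type $(p,q)$. Since $\tau^2=-1$ on $E$, we have
\begin{align*}
\beta(e^a\wedge u,v)&=(-1)^{p+1}\beta(u,\tau e^a\wedge v),\\
\beta(\tau e^a\wedge u,v)&=(-1)^{p}\beta(u,e^a\wedge v).
\end{align*}
If $u$ or $v$ has compact support, integration by parts therefore gives
\begin{equation}\label{parts}
B(\partial u,v)=(-1)^pB(u,\dJ v),\qquad B(\dJ u,v)=(-1)^{p+1}B(u,\partial v).
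\end{equation}

The next lemma is a version of Verbitsky's identities \cite{Verbitsky} with coefficients in $\Lambda^{0,q}$. Our factor $q_1\cdots q_n$ corresponds to his twist by a square root of the canonical bundle. As the normalization matters, we include a proof.

\begin{lemma}\label{kaehler}
\begin{enumerate}
\item[]
\item If $u\in L^2$ has type $(p,q)$ with $p=n-k\leq n$ and $L^{k+1}u=0$, then
$$k!\,\|u\|_\lambda^2=(-1)^{p(p-1)/2}B(u,L^ku).$$
\item We have $\partial^*=[\Lambda,\dJ]$ and $\dJ^*=-[\Lambda,\partial]$.
\item Each of $\partial,\partial^*$ anticommutes with each of $\dJ,\dJ^*$. Moreover
$$\square_\lambda:=\partial\partial^*+\partial^*\partial=\dJ\dJ^*+\dJ^*\dJ,$$
and this operator commutes with $\partial,\dJ,L$ and their adjoints.
\end{enumerate}
\end{lemma}

\begin{proof}
At a point, $\Lambda^{*,0}$ is the graded tensor product of the exterior algebras on the pairs $e^{2i-1},e^{2i}$, and $L,\Lambda$ are sums of operators on these factors. Write $\sigma_i=e^{2i-1}\wedge e^{2i}$. On the $i$-th factor $L1=q_i\sigma_i$ and $\Lambda\sigma_i=q_i^{-1}$. Hence $L,\Lambda$ generate an $\mathfrak{sl}_2$, with $[L,\Lambda]=p-n$ on $\Lambda^{p,q}$.

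The Weyl element $w=e^Le^{-\Lambda}e^L$ acts on the $i$-th factor by $1\mapsto q_i\sigma_i$ and $\sigma_i\mapsto-q_i^{-1}$, and it fixes the odd part. Let $m,m'$ be monomials of type $(p,q)$. Then $\beta(m,wm')=0$ if they are distinct. Suppose that $N_i=1$ for $s$ indices and $N_i=2$ for $t$ indices of $m$, so that $p=s+2t$. Then
$$\beta(m,wm)=(-1)^{s(s-1)/2+t}\prod_iq_i^{1-N_i}.$$
The sign equals $\epsilon_p:=(-1)^{p(p-1)/2}$. So for forms of type $(p,q)$ we have
\begin{equation}\label{star}
(u,v)_\lambda=\epsilon_pB(u,wv).
\end{equation}
In (1) the form $u$ is a lowest weight vector of weight $-k$. Hence $wu=L^ku/k!$, and (1) follows.

The operator $\partial$ commutes with $L$ and raises $p$ by one, and $\operatorname{ad}\Lambda$ is nilpotent. So $\partial$ is the highest weight vector of a two-dimensional representation of $\mathfrak{sl}_2$, which implies $w^{-1}\partial w=[\Lambda,\partial]$. The same holds for $\dJ$. Using \eqref{parts}, \eqref{star} and $\epsilon_{p+1}=(-1)^p\epsilon_p$ we find
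$$(\partial u,v)_\lambda=\epsilon_{p+1}B(\partial u,wv)=\epsilon_pB(u,\dJ wv)=(u,[\Lambda,\dJ]v)_\lambda.$$
The second formula in \eqref{parts} gives the formula for $\dJ^*$ in the same way. This proves (2).

For (3), apply $\operatorname{ad}\Lambda$ to the relations $\dJ^2=0$, $\partial^2=0$ and $\partial\dJ+\dJ\partial=0$. By (2), the first two show that $\partial^*$ anticommutes with $\dJ$ and that $\dJ^*$ anticommutes with $\partial$. The third shows that the two Laplacians agree. In particular $\square_\lambda$ commutes with $\partial$ and $\dJ$. Further $[L,\partial^*]=[L,[\Lambda,\dJ]]=\dJ$, so $[L,\square_\lambda]=\partial\dJ+\dJ\partial=0$. The remaining relations follow by taking adjoints.
\end{proof}

We will use Chernoff's theorem \cite{Chernoff}: on a Hermitian bundle over a complete manifold, all powers of a symmetric first order operator with bounded principal symbol are essentially self-adjoint on $C_c^\infty$. This applies to $\partial+\partial^*$, whose square is the elliptic operator $\square_\lambda$. So $\square_\lambda$ is self-adjoint and non-negative on the domain $\{x\in L^2\mid\square_\lambda x\in L^2\}$, and $C_c^\infty$ is dense in this domain for the graph norm. Here and below, derivatives of $L^2$ forms are taken in the sense of distributions.

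Let $\cH_\lambda$ be the kernel of $\square_\lambda$ in $L^2$. Its elements are smooth, and it is preserved by the bounded operators $L$ and $\Lambda$. The identity
$$(\square_\lambda x,x)_\lambda=\|\partial x\|_\lambda^2+\|\partial^*x\|_\lambda^2=\|\dJ x\|_\lambda^2+\|\dJ^*x\|_\lambda^2$$
extends from $C_c^\infty$ to the domain, so all four operators vanish on $\cH_\lambda$. Since $g$ is K\"ahler, $\cH_0$ is the usual space of $L^2$ harmonic forms.

The following closed subspaces of $L^2$ do not depend on $\lambda$:
$$\cZ:=\{u\in L^2\mid\partial u=0\},\qquad\cB:=\overline{\partial C_c^\infty},\qquad\cB_J:=\overline{\dJ C_c^\infty}.$$
A form in $\cZ$ is orthogonal to $\cB$ if and only if it is killed by $\partial^*$. Thus for the product $(\,,)_\lambda$ we have
\begin{equation}\label{hodge}
\cZ=\cH_\lambda\oplus\cB,\qquad \cH_\lambda\perp\cB,\qquad\cH_\lambda\perp\cB_J.
\end{equation}
All these spaces are bigraded.

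\subsection{Moving harmonic forms to infinity}
Call a form $\alpha\in\cH_0$ of type $(p,q)$ with $p=n-k\leq n$ \emph{$\Omega$-primitive} if $\Omega^{k+1}\wedge\alpha=0$. By \eqref{hodge} there is a unique $\alpha_\lambda\in\cH_\lambda$ with $\alpha_\lambda-\alpha\in\cB$, and it has type $(p,q)$.

\begin{proposition}\label{norm}
If $\alpha$ is $\Omega$-primitive, then $\|\alpha_\lambda\|_\lambda=\|\alpha\|$ for all $\lambda\geq0$.
\end{proposition}

\begin{proof}
We first show that for all $j\geq1$
\begin{equation}\label{congruence}
Q_\lambda^j\wedge\alpha_\lambda\equiv\Omega^j\wedge\alpha\pmod{\cB}.
\end{equation}
Multiplication by the bounded $\partial$-closed form $Q_\lambda$ preserves $\cB$, so we may replace $\alpha_\lambda$ by $\alpha$ on the left. Next we use Gromov's cutoff argument \cite{Gromov}. We have $Q_\lambda^j-\Omega^j=\partial\eta$, where
$$\eta=\lambda\,\dJ\psi\wedge\sum_{i=0}^{j-1}Q_\lambda^i\wedge\Omega^{j-1-i}$$
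is bounded by Assumption \ref{assum}. As $M$ is complete, there are functions $\chi_r\in C_c^\infty$ with $0\leq\chi_r\leq1$, $\chi_r\to1$ pointwise and $\sup|d\chi_r|\to0$. Then $\partial(\chi_r\eta\wedge\alpha)$ converges to $\partial\eta\wedge\alpha$ in $L^2$. This proves \eqref{congruence}.

Taking $j=k+1$ we find $Q_\lambda^{k+1}\wedge\alpha_\lambda\in\cH_\lambda\cap\cB=0$. So Lemma \ref{kaehler}(1) applies to $\alpha_\lambda$. By \eqref{parts}, the pairing $B$ vanishes if one argument lies in $\cB$ and the other is a $\dJ$-closed $L^2$ form. Both $Q_\lambda^k\wedge\alpha_\lambda$ and $\alpha$ are $\dJ$-closed, so
$$B(\alpha_\lambda,Q_\lambda^k\wedge\alpha_\lambda)=B(\alpha,Q_\lambda^k\wedge\alpha_\lambda)=B(\alpha,\Omega^k\wedge\alpha).$$
The claim follows from Lemma \ref{kaehler}(1) for the parameters $\lambda$ and $0$.
\end{proof}

If $k>0$, Lemma \ref{estimates}(2) now shows that $\alpha_\lambda$ tends to $0$ in $L^2$ on every compact set.

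\subsection{Completing Dolbeault cocycles to closed forms}
To draw a conclusion about the de Rham class of $\alpha$, we add forms of types $(p-j,q+j)$ to $\alpha_\lambda$. We need the following form of the $\partial\dJ$-lemma. Its constant is independent of $\lambda$, and it does not require any operator to have closed range.

\begin{lemma}\label{solve}
Let $v\in L^2$ be a form of pure type with $\partial\dJ v=0$. For every $\lambda$ there is a form $y\in\cB_J$ of the same type such that
$$\partial y=\dJ v\qquad\text{and}\qquad\|y\|_\lambda\leq\|v\|_\lambda.$$
\end{lemma}

\begin{proof}
Write $\square=\square_\lambda$. For $x\in C_c^\infty$, Lemma \ref{kaehler}(3) gives
\begin{align*}
\|\square x\|_\lambda^2&=(\square\dJ x,\dJ x)_\lambda+(\square\dJ^*x,\dJ^*x)_\lambda\\
&\geq\|\partial\dJ x\|_\lambda^2+\|\partial^*\dJ x\|_\lambda^2.
\end{align*}
By density this inequality holds for all $x$ in the domain of $\square$, and for such $x$ the form $\partial^*\dJ x=-\dJ\partial^*x$ lies in $\cB_J$.

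For $\delta>0$ put $x_\delta:=(\square+\delta)^{-1}v$. The $L^2$ form $\partial\dJ x_\delta$ satisfies
$$(\square+\delta)\,\partial\dJ x_\delta=\partial\dJ v=0,$$
so it is zero. The form $y_\delta:=\partial^*\dJ x_\delta\in\cB_J$ therefore satisfies
$$\partial y_\delta=\square\dJ x_\delta=\dJ(v-\delta x_\delta),\qquad\|y_\delta\|_\lambda\leq\|\square x_\delta\|_\lambda\leq\|v\|_\lambda.$$
By the spectral theorem, $\delta x_\delta$ converges for $\delta\to0$ to the projection of $v$ to $\cH_\lambda$, which is $\dJ$-closed. So we can take for $y$ any weak limit of the $y_\delta$ along a sequence $\delta\to0$.
\end{proof}

\begin{proposition}\label{escape}
Let $\alpha\in\cH_0$ be $\Omega$-primitive of type $(p,q)$ with $p=n-k$. For every $\lambda\geq1$ there is a $d$-closed $L^2$ form $u^\lambda$ such that $u^\lambda-\alpha\in\overline{dC_c^\infty}$ and such that for every compact set $U$
$$\int_U|u^\lambda|^2\leq C_U\,\lambda^{-k}\|\alpha\|^2,$$
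with $C_U$ independent of $\lambda$.
\end{proposition}

\begin{proof}
Put $u_{-1}:=0$ and $u_0:=\alpha_\lambda$. We construct $u_j\in\cB_J$ of type $(p-j,q+j)$ for $j\geq1$ such that
\begin{equation}\label{descent}
\dJ u_j=0,\qquad\partial u_j=-\dbar u_{j-1},\qquad\|u_j\|_\lambda^2\leq(C_1\lambda)^j\|\alpha\|^2.
\end{equation}
For $j=0$ these conditions hold by Proposition \ref{norm}. Suppose they hold for $j$, and let $v:=Ru_j\in L^2$. Since $\dJ u_j=0$, Lemma \ref{relations} gives $\dJ v=-\dbar u_j$. Hence
$$\partial\dJ v=-\partial\dbar u_j=\dbar\partial u_j=-\dbar^2u_{j-1}=0.$$
Lemma \ref{solve} provides $u_{j+1}\in\cB_J$ with $\partial u_{j+1}=-\dbar u_j$ and $\|u_{j+1}\|_\lambda\leq\|Ru_j\|_\lambda$. Elements of $\cB_J$ are $\dJ$-closed, and Lemma \ref{estimates}(1) gives the bound in \eqref{descent}. This completes the induction.

By its type, $u_{p+1}=0$. So $u^\lambda:=u_0+\dots+u_p$ satisfies
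$$du^\lambda=\partial u_0+\sum_{j=0}^p(\dbar u_j+\partial u_{j+1})=0.$$
The closed form $u^\lambda-\alpha$ lies in $\cB+\cB_J$. By \eqref{hodge} for the parameter $0$, it is orthogonal to $\cH_0$ for the original product. On a complete manifold, the space of closed $L^2$ forms is the orthogonal sum of $\cH_0$ and $\overline{dC_c^\infty}$ \cite[\S\S32, 35]{deRham}. Thus $u^\lambda-\alpha\in\overline{dC_c^\infty}$.

Finally, Lemma \ref{estimates}(2) for the type $(p-j,q+j)$ gives
$$\int_U|u_j|^2\leq c_U^{-1}\lambda^{-k-j}\|u_j\|_\lambda^2\leq c_U^{-1}C_1^j\,\lambda^{-k}\|\alpha\|^2.$$
Summing over $j$ proves the estimate.
\end{proof}

\subsection{End of the proof}
We will use that $\int_Mu\wedge v=0$ whenever $u\in\overline{dC_c^\infty}$ and $v$ is a closed $L^2$ form. This follows from Stokes' theorem by continuity.

\begin{proof}[Proof of Theorem \ref{exact}]
First let $\alpha\in\cH_0$ be $\Omega$-primitive of type $(p,q)$ with $p<n$. For any closed compactly supported form $\gamma$, Proposition \ref{escape} gives
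$$\int_M\alpha\wedge\gamma=\int_Mu^\lambda\wedge\gamma\longrightarrow0\qquad(\lambda\to\infty).$$
By Poincar\'e duality $\alpha$ is exact.

Now let $\alpha\in\cH_0$ have type $(p,q)$ with $p\neq n$. The $\mathfrak{sl}_2$-action on $\cH_0$ gives a decomposition $\alpha=\sum_j\Omega^j\wedge\alpha_j$, where $\alpha_j$ is $\Omega$-primitive of type $(p-2j,q)$ and $p-2j\leq n$. A term with $p-2j=n$ has $j>0$, so it is zero. All other terms are exact by the first step, because $d\Omega=0$. Hence $\alpha$ is exact.

By complex conjugation the same holds if $q\neq n$. An $L^2$ harmonic form of degree $\neq2n$ is a sum of forms of these two kinds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\gamma$ be a real closed compactly supported form of degree $d$, and let $\alpha$ be its orthogonal projection to $\cH_0$. Then $\gamma-\alpha\in\overline{dC_c^\infty}$.

Suppose $d\neq2n$. The harmonic form $*\alpha$ is exact by Theorem \ref{exact}, so
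$$\|\alpha\|^2=\int_M\alpha\wedge*\alpha=\int_M\gamma\wedge*\alpha=0.$$
Thus $\gamma\in\overline{dC_c^\infty}$. It therefore pairs to zero with all of $H_c^{4n-d}(M)$, so it is exact. This proves (1).

Suppose $d=2n$, and let $\omega$ be one of $\omega_I,\omega_J,\omega_K$. Multiplication by $\omega$ preserves $\cH_0$ and $\overline{dC_c^\infty}$. So $\omega\wedge\alpha$ is the harmonic projection of $\omega\wedge\gamma$. This form has degree $2n+2$, so $\omega\wedge\alpha=0$ by the previous paragraph.

In particular $\Omega\wedge\alpha=\bar\Omega\wedge\alpha=0$. Multiplication by $\Omega$ is injective on $\Lambda^{p,q}$ for $p<n$, and multiplication by $\bar\Omega$ is injective for $q<n$. Hence $\alpha$ has type $(n,n)$. It is also primitive for $\omega_I$, so Weil's formula gives $*\alpha=(-1)^n\alpha$. We conclude that
$$(-1)^n\int_M\gamma\wedge\gamma=(-1)^n\int_M\alpha\wedge\alpha=\|\alpha\|^2\geq0.$$
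This proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cycles}]
Poincar\'e duality identifies $H_c^{4n-j}(M)\to H^{4n-j}(M)$ with the map from $H_j(M)$ to Borel--Moore homology. A class in its kernel maps to zero in $H_j(M,M\setminus U)$ for every compact set $U$, so it comes from infinity. For $j\neq2n$ the kernel is everything. For $j=2n$ it is the radical of a semidefinite form, so it contains every class with $Z\cdot Z=0$. Conversely, a class that comes from infinity has two disjoint representatives, so its self-intersection is $0$. This proves (1).

If $N$ is Lagrangian for a K\"ahler form, the corresponding complex structure identifies $TN$ with the normal bundle. This changes the orientation by $(-1)^{2n(2n-1)/2}=(-1)^n$. So $N\cdot N=(-1)^n\chi(N)$, and (2) follows from (1) and the Cauchy--Schwarz inequality.
\end{proof}

\section{Construction of the plurisubharmonic function}

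It remains to prove the following statement.

\begin{proposition}\label{existence}
Every manifold $M$ as in Theorem \ref{main} satisfies Assumption \ref{assum}.
\end{proposition}

We follow the method used in the K\"ahler case in \cite{Wu,NT}: we smooth a Busemann function by the heat flow and apply a strong maximum principle. In this section $M$ is a complete non-compact hyperk\"ahler manifold, and $\Delta=\nabla^*\nabla\geq0$ acts on functions and on tensors. It is essentially self-adjoint on $C_c^\infty$.

\subsection{A curvature identity}
We choose the sign of the curvature tensor so that $\Rm(X,Y,Y,X)$ is the sectional curvature for orthonormal $X,Y$. Since $g$ is K\"ahler for $I$, the Bianchi identity gives
$$\Rm(X,IX,IY,Y)=\Rm(X,Y,Y,X)+\Rm(X,IY,IY,X).$$
Replacing $Y$ by $JY$ changes the sign of the left hand side, because curvature endomorphisms commute with $J$ and $IJ=-JI$. Adding the two equations we get
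\begin{equation}\label{curv}
\sum_{A\in\{1,I,J,K\}}\Rm(X,AY,AY,X)=0.
\end{equation}

\begin{lemma}\label{hessian}
\begin{enumerate}
\item[]
\item For smooth functions $\varphi$ we have $\Hess^+\Delta\varphi=\Delta\Hess^+\varphi$.
\item Let $\rho$ be the distance from a point $o\in M$, and let $r>0$. The function
$$\varphi:=\frac{1}{2r}\max(0,r^2-\rho^2)$$
is $1$-Lipschitz, has compact support, and satisfies $\Hess^+\varphi\geq-g/r$ in the sense of distributions.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On a Ricci-flat manifold $\nabla^2\Delta\varphi=\Delta\nabla^2\varphi-2\mathcal{R}(\nabla^2\varphi)$. Here $\mathcal{R}$ is the self-adjoint operator on symmetric forms given in an orthonormal basis $Y_a$ by
$$(\mathcal{R}h)(X,X)=\sum_{a,b}h(Y_a,Y_b)\Rm(X,Y_a,Y_b,X).$$
Diagonalizing $h\in\cS$ and using \eqref{curv}, we see that $\mathcal{R}$ kills $\cS$. Hence its image is orthogonal to $\cS$, and projecting to $\cS$ gives (1).

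(2) Only the inequality needs proof. Let $c\colon[0,1]\to M$ be a minimal geodesic from $o$ to $x$. Extend each small $Y\in T_xM$ to a parallel field along $c$ and put
$$F(\exp_xY):=\frac12\int_0^1\Big|\frac{d}{ds}\exp_{c(s)}\big(sY(s)\big)\Big|^2ds.$$
Then $F$ is smooth near $x$, and $F\geq\rho^2/2$ with equality at $x$. The second variation formula gives
$$\nabla^2F(Y,Y)=|Y|^2-\int_0^1s^2\Rm(c',Y,Y,c')\,ds.$$
By \eqref{curv} we get $\Hess^+F=g$ at $x$.

So at every point $\varphi$ is touched from below by a smooth function, either $0$ or $(r^2-2F)/2r$, with $\Hess^+\geq-g/r$ at that point. The Hessians of these functions are locally uniformly bounded, so $\varphi$ is locally semiconvex. Its distributional Hessian is therefore a measure with non-negative singular part. By Alexandrov's theorem, the density of this measure is almost everywhere the pointwise second derivative of $\varphi$, which dominates the Hessian of the touching function. This proves (2).
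\end{proof}

\subsection{Smoothing a Busemann function}
Let $P_t=e^{-t\Delta}$ be the heat semigroup on functions, with kernel $p_t(x,y)$. We use the following standard consequences of non-negative Ricci curvature: $P_t1=1$, the operators $P_t$ preserve $1$-Lipschitz functions, and $\int_Mp_t(x,y)d(x,y)^2dy\leq8nt$. In particular every $1$-Lipschitz function $b$ satisfies
\begin{equation}\label{close}
|P_tb-b|\leq\sqrt{8nt}.
\end{equation}

Choose a unit speed ray $\sigma\colon[0,\infty)\to M$ and define
$$b(x):=\max\Big(0,\ \lim_{r\to\infty}\big(r-d(\sigma(r),x)\big)\Big).$$
This function is non-negative and $1$-Lipschitz. It is unbounded, since $b(\sigma(r))=r$.

\begin{lemma}\label{psh}
For all $t>0$ we have $\Hess^+P_tb\geq0$.
\end{lemma}

\begin{proof}
Let $T\geq0$ be a smooth compactly supported section of $\cS$ and put $T_t:=e^{-t\Delta}T$. We first check that $T_t\geq0$. For $s>0$, the section $(1+s\Delta)^{-1}T$ is the unique minimizer of
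$$\|V-T\|^2+s\|\nabla V\|^2.$$
The fiberwise projection onto the convex cone of non-negative forms is $1$-Lipschitz, commutes with parallel transport and fixes $T$. So it does not increase either term, and the minimizer is non-negative. The same argument applies to any non-negative $L^2$ section. Hence $T_t=\lim_m(1+t\Delta/m)^{-m}T\geq0$. Also $\tr T_t=P_t\tr T$, so $\int_M\tr T_t=\int_M\tr T$.

Next let $\varphi\in C_c^\infty(M)$. Bochner's identity $\|\nabla^2\varphi\|=\|\Delta\varphi\|$ extends to the domain of $\Delta$. So $t\mapsto\Hess^+P_t\varphi$ is a $C^1$ curve in $L^2$, and it solves the heat equation by Lemma \ref{hessian}(1). By self-adjointness it equals $e^{-t\Delta}\Hess^+\varphi$. If $D$ denotes the formal adjoint of $\Hess^+$, this means that
$$P_t(DT)=D(T_t).$$

Now let $\varphi_r$ be the function of Lemma \ref{hessian}(2) for the point $o=\sigma(r)$. It has compact support, so we may test its Hessian against $T_t$ and obtain
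$$\int_M(P_t\varphi_r)\,DT=\int_M\varphi_r\,D(T_t)\geq-\frac1r\int_M\tr T_t=-\frac1r\int_M\tr T.$$
We have $0\leq\varphi_r\leq d(\sigma(0),\cdot)$, and $\varphi_r\to b$ pointwise as $r\to\infty$. Dominated convergence gives $\int_M(P_tb)\,DT\geq0$. As $T\geq0$ was arbitrary, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{existence}}
Suppose first that $M$ is non-compact and irreducible. Define
$$\psi:=\int_0^\infty e^{-t}P_{t+1}b\,dt.$$
This function is non-negative and $1$-Lipschitz, and $\psi-b$ is bounded by \eqref{close}. Integration by parts in $t$ shows that $\psi+\Delta\psi=P_1b$ as distributions, so $\psi$ is smooth. By Lemmas \ref{hessian}(1) and \ref{psh}, the tensor $h:=\Hess^+\psi$ satisfies
\begin{equation}\label{super}
h\geq0,\qquad h+\Delta h\geq0.
\end{equation}
Its trace is $-\Delta\psi=\psi-P_1b$, which is bounded by \eqref{close}. Hence $h\leq Cg$.

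The tensor $h$ is not identically zero. Otherwise $\psi$ would be a non-negative harmonic function, hence constant by Yau's Liouville theorem \cite{Yau}, whereas $\psi$ is unbounded.

We claim that $\ker h$ is a parallel subbundle. This is Hamilton's strong maximum principle \cite{Hamilton} in elliptic form, and we recall the argument. Let $m_l\geq0$ be the sum of the $l$ smallest eigenvalues of $h$. At a point $x$ choose corresponding orthonormal eigenvectors $X_1,\dots,X_l$, and extend them by parallel transport along radial geodesics. The smooth function $F=\sum_ah(X_a,X_a)$ satisfies $F\geq m_l$, with equality at $x$. By \eqref{super} we have $F+\Delta F\geq0$ at $x$. So $m_l+\Delta m_l\geq0$ in the barrier sense. By the strong maximum principle \cite{Calabi}, $m_l$ vanishes either everywhere or nowhere. Thus $h$ has constant rank and $\ker h$ is a smooth subbundle.

Let $X$ be a local section of $\ker h$. Differentiating $h(X,\cdot)=0$ twice gives, in an orthonormal frame $Y_a$,
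$$0\leq(h+\Delta h)(X,X)=-2\sum_ah(\nabla_{Y_a}X,\nabla_{Y_a}X).$$
Since $h\geq0$, all $\nabla_{Y_a}X$ lie in $\ker h$. This proves the claim.

The subbundle $\ker h$ is invariant under $I,J,K$ and is not all of $TM$. By irreducibility it is zero, so $\psi$ satisfies Assumption \ref{assum}.

Finally, suppose that $M$ is simply connected and has no compact de Rham factor. The complex structures commute with the holonomy group, so they preserve the flat factor and each non-flat factor. Thus $M$ is a product of complete, non-compact, irreducible hyperk\"ahler manifolds, the flat factor being a product of copies of $\bH$. The sum of the functions constructed on the factors satisfies Assumption \ref{assum}. \qed

\end{document}
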